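# The relative birational Hom-conjecture over function fields of any characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the relative form of Grothendieck's birational anabelian Hom-conjecture over every base field that is a function field of positive dimension. This includes all infinite finitely generated fields of characteristic $p$, as well as $\mathbb C(t)$ and $\overline{\mathbb F}_p(t)$. In characteristic $p$ we also prove the absolute conjecture for every homomorphism that does not factor through the Galois group of a global field. The starting point is Topaz's observation that the Galois action of a non-Henselian base field detects the valuations that are trivial on constants.

## 1. Introduction

For a field $M$, write $\bar M$ for an algebraic closure, $M^i$ for the perfect closure, and $G_M=\operatorname{Aut}(\bar M/M)$. Homomorphisms of topological groups are continuous, and *open* means having open image. An embedding $\iota:\bar K\to\bar L$ *induces* $\sigma:G_L\to G_K$ if
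$$g\circ\iota=\iota\circ\sigma(g)\qquad(g\in G_L).$$
We then call $\sigma$ *geometric*.

Grothendieck's birational Hom-conjecture says that every open homomorphism between absolute Galois groups of infinite finitely generated fields is geometric. Its *relative form* concerns homomorphisms over $G_B$, where $B$ is a common base field.

### Previous results

- For isomorphisms, the conjecture is a theorem of Neukirch, Uchida and Pop [P1].
- Mochizuki [Mo, Theorem B] proved the relative form for regular finitely generated extensions of a sub-$p$-adic field, that is, a subfield of a finitely generated extension of $\mathbb Q_p$. Corry and Pop [CoP] gave a pro-$p$ version. These results rest on $p$-adic Hodge theory.
- The absolute form for number fields is proved in a 2026 preprint of OpenAI [OA2], building on Uchida [U] and Hoshi.
- In characteristic $p$, Saïdi and Tamagawa [ST] treated homomorphisms between Galois groups of global function fields under extra conditions on decomposition and inertia groups. They note that it is unclear how to adapt Mochizuki's method to positive characteristic.
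- Over algebraically closed constants, isomorphisms are understood in dimension at least two by [OA1], following [BT1, P2]. Pop [P3] treats homomorphisms that are assumed to respect decomposition graphs and rational quotients.
- Topaz [T1] treated isomorphisms in dimension at least three over non-Henselian base fields.

### New results

**Theorem A.** *Let $B$ be a field that is finitely generated and transcendental over some subfield. Let $K$ and $L$ be regular finitely generated extensions of $B$. Then*
$$\operatorname{Hom}_B(K,L^i)\longrightarrow \operatorname{Hom}^{\rm open}_{G_B}(G_L,G_K)/\operatorname{Inn}(G_{K\bar B})$$
*is bijective. The same holds for the geometrically pro-$\ell$ quotients of $G_K$ and $G_L$, for every prime $\ell\neq\operatorname{char}B$.*

This settles the relative conjecture over every infinite finitely generated field of positive characteristic, in all dimensions and with no local hypothesis. To my knowledge it was not known over any field of positive characteristic, nor over $\mathbb C(t)$.

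**Theorem B.** *Let $K,L$ be infinite finitely generated fields and let $\sigma:G_L\to G_K$ be open. Then $K$ and $L$ have the same characteristic. Moreover $\sigma$ is geometric, except possibly when the characteristic is positive and $\sigma$ factors through $G_L\twoheadrightarrow G_{F_0}$ for a global function field $F_0\subset L$.*

*The whole birational Hom-conjecture is equivalent to its special case for two global function fields.*

That last special case is **not** proved here. The characteristic zero part of Theorem B is a short deduction from [Mo] and [OA2], and nothing else in this paper depends on those works.

Fix a prime $\ell$. Call a field $b$ *admissible* if it has no nontrivial Henselian valuation and $G_b$ has an infinite pro-$\ell$ subgroup. Finite fields and all rational function fields $k_0(t)$ are admissible.

**Theorem C.** *Let $K/k_0$ and $L/m_0$ be finitely generated transcendental extensions of characteristic $\ne\ell$, with $k_0$ admissible. Let $\sigma:G_L\to G_K$ be open and map $G_{L\bar m_0}$ onto an open subgroup of $G_{K\bar k_0}$. Then either $\sigma$ is geometric, or it factors through $G_L\twoheadrightarrow G_{F_0}$ for a subfield $F_0\subset L$ of transcendence degree one over $m_0$.*

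### Method and credit

The obstacle for homomorphisms is that decomposition groups need not map to decomposition groups. Topaz's Key Lemma [T1, 4.5] observes that a valuation with open stabiliser in the Galois group of a non-Henselian base is trivial on the constants. In §4 we apply this idea to the canonical valuation attached to the *image* of an inertia group. The result is a partial local correspondence, in the spirit of [U].

In §5, an Albanese argument of Castelnuovo–de Franchis type shows that one-dimensional subfields go to one-dimensional subfields. For isomorphisms, [OA1] obtains this by a different argument. In §§6–7 we recover the field embedding from relations among three pencils. The idea of comparing the pencils $(x-a)/(y-a)$ comes from Bogomolov and Tschinkel [BT2]; see also [CaP, BRT].

## 2. Preliminaries

"Sylow" means pro-$\ell$ Sylow. A field is *$\ell$-closed* if it has no cyclic extension of degree $\ell$.

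### Cohomology

Let $m$ be algebraically closed of characteristic $\neq\ell$, and fix $\mathbb Z_\ell(1)\cong\mathbb Z_\ell$. For $M/m$ finitely generated, put $H(M)=\operatorname{Hom}(G_M,\mathbb Q_\ell)$. For any extension $\Omega/m$, put $H(\Omega)=\varinjlim H(M)$, taken over finitely generated subextensions. The transition maps are injective.

Write $[x]$ for the class of $x$ in $\Omega^\times/m^\times$, with additive notation. This group is a $\mathbb Q$-vector space when $\Omega$ is algebraically closed. Kummer theory gives
$$(\Omega^\times/m^\times)\otimes\mathbb Q_\ell\hookrightarrow H(\Omega),\tag{1}$$
which we treat as an inclusion. It is injective because each prime divisor $Z$ of a normal projective model has a residue map $\partial_Z:H(M)\to\mathbb Q_\ell$ extending $\operatorname{ord}_Z$.

If $V$ is a smooth model of $M$, purity identifies the finite-dimensional space $H^1(V,\mathbb Q_\ell)$ with the classes having no residue on $V$. A class on a curve is *ramified* if it has a nonzero residue at some point of the smooth projective model. An automorphism $g$ of $\Omega$ preserving $m$ acts on $H(\Omega)$, and
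$$g\cdot[x]=\chi(g)^{-1}[gx],\tag{2}$$
where $\chi$ is the $\ell$-adic cyclotomic character.

A *curve field* of $\Omega$ is a relatively algebraically closed subextension of transcendence degree one over $m$. Two distinct curve fields are algebraically independent. We use three standard facts.

- **(H1)** If $F_1,\dots,F_n$ are algebraically independent curve fields, the sum of the $H(F_j)$ is direct. Indeed $G_{M_1\cdots M_n}\to\prod G_{M_j}$ is onto for finitely generated $M_j\subset F_j$.
- **(H2)** $H(\bar M)^{G_M}=H(M)$ for $M/m$ finitely generated.
- **(H3)** Let $M$ be any field and $F\subset\bar M$ an algebraically closed subfield stable under $G_M$. Then $F=\overline{F\cap M}$, and $G_M\to G_{F\cap M}$ is onto with kernel $G_{MF}$.

**Lemma 1.** *Let $\Omega/m$ be algebraically closed of characteristic exponent $p$. Suppose $u,u'\in\Omega\smallsetminus m$ and $q\in\mathbb Q_\ell$ satisfy $[u']=q[u]$ and $[u'-1]=q[u-1]$. Then $q\in p^{\mathbb Z}$ and $u'=u^q$.*

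*Proof.* By (1), $q\in\mathbb Q^\times$. After a Frobenius twist of $u$, we may assume $q=a/n$ with $n>0$ and $a,n$ prime to $p$. Write $u=x^n$. Then $u'=\alpha x^a$ with $\alpha\in m^\times$, and $n[\alpha x^a-1]=a[x^n-1]$. The zeros of both binomials in $m^\times$ are simple. Hence $a=n$ and $\alpha=1$. ∎

**Lemma 2** (cf. [KL]). *Let $M$ be a finitely generated field of characteristic $\neq\ell$, and let $M_0$ be the algebraic closure of the prime field in $M$. Every homomorphism $G_M\to\mathbb Q_\ell$ factors through $G_{M_0}$.*

*Proof.* Its restriction is a Galois-invariant class in $H(M\bar M_0)$. Its residues vanish, since open subgroups of $G_{M_0}$ have no invariants in $\mathbb Q_\ell(-1)$. So it lies in $H^1$ of a smooth projective alteration. That space is pure of weight one and has no invariants under open subgroups. ∎

### Quoted results

**(V1) Alternating pairs** ([T1, Theorem 2.6]; see [AEJ, T2]). Let $f,h:M^\times\to\mathbb F_\ell$ be linearly independent homomorphisms that kill $-1$. Suppose $f(x)h(1-x)=f(1-x)h(x)$ for all $x\ne0,1$. Then $M$ has a valuation whose principal units are killed by $f$ and $h$, and whose value group is not $\ell$-divisible.

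**(V2) The canonical valuation** [Ko]. A valuation of $M$ is *$\ell$-Henselian* if it extends uniquely to the maximal pro-$\ell$ extension $M(\ell)$. If some such valuation has $\ell$-closed residue field, there is a unique coarsest one with this property. Otherwise there is a unique finest $\ell$-Henselian valuation. In either case it is called *canonical*.

**(V3) Descent** ([EP, §4.4]; [T1, Fact 4.1]). Suppose a finite extension of $b$ is not separably closed and has a nontrivial Henselian valuation. Then $b$ has a nontrivial Henselian valuation.

We also use the following geometric facts.

- Every function field over $m$ has a finite extension with a smooth projective model [dJ].
- An open subset $V$ of a smooth projective variety has an Albanese map to a semi-abelian variety $A$, which identifies $H^1(V,\mathbb Q_\ell)$ with $H^1(A,\mathbb Q_\ell)=\operatorname{Hom}(T_\ell A,\mathbb Q_\ell)$ (Serre; see [SS]).
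- The automorphism group of a smooth projective curve of genus $\ge2$ acts faithfully on its $H^1$.

## 3. The general statement

Let $K/k_0$ and $L/m_0$ be finitely generated extensions of characteristic $\ne\ell$, with $K/k_0$ transcendental. Put $k=\bar k_0$ and $m=\bar m_0$. Let $\tilde K\subset\bar K$ be a perfect, $\ell$-closed, normal extension of $K$ containing $k$. Put
$$\Pi=\operatorname{Aut}(\tilde K/K),\qquad \Delta=\operatorname{Aut}(\tilde K/Kk),\qquad \Delta_L=G_{Lm}.$$
Let $\sigma:G_L\to\Pi$ be open. We assume one of the following.

- **(I)** $k_0=m_0$, the fields $K$ and $L$ contain a common field $b=k_0(t)$, and $\tilde K$ and $\bar L$ contain a common algebraic closure $\bar b$. Moreover $\sigma(g)|_{\bar b}=g|_{\bar b}$ for all $g$.
- **(II)** $k_0$ and $m_0$ are finite.
- **(III)** $k_0$ is admissible and $\sigma(\Delta_L)$ is an open subgroup of $\Delta$.

In case (I) we have $\sigma^{-1}(\Delta)=\Delta_L$, so $\sigma(\Delta_L)$ is again open in $\Delta$.

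**Theorem 3.** *Either $\sigma$ is induced by an embedding $\tilde K\to\bar L$, or $\sigma(G_{LF})=1$ for a $G_L$-stable curve field $F$ of $\bar L/m$. In case (I) the first alternative always holds. An inducing embedding is unique up to powers of Frobenius.*

### Pulling back classes

Elements of $H(\bar L)$ are germs of homomorphisms from open subgroups of $\Delta_L$ to $\mathbb Q_\ell$. Since $\tilde K$ is $\ell$-closed, elements of $H(\tilde K)$ are likewise germs on $\Delta$.

A germ *vanishes* on a closed subgroup $D$ if a representative vanishes on an open subgroup of $D$. Every representative then vanishes on the part of $D$ where it is defined. Vanishing can be tested on a Sylow subgroup of $D$.

Put $\Delta'=\Delta$ in cases (I) and (III). In case (II), let $\Delta'$ be the kernel of $\Pi\to G_{k_0}\to\mathbb Z_\ell$. In all cases:

> $(*)$ The group $\Delta'/\Delta$ has order prime to $\ell$, we have $\sigma(\Delta_L)\subset\Delta'$, and $\sigma$ maps each Sylow subgroup of $\Delta_L$ onto an open subgroup of a Sylow subgroup of $\Delta$.

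Only case (II) needs an argument. There Lemma 2 shows that $\sigma^{-1}(\Delta')$ is the kernel of $G_L\to G_{m_0}\to\mathbb Z_\ell$. This kernel has open image in $\Delta'$ and has the same Sylow subgroups as $\Delta_L$.

Let $H'\subset H(\tilde K)$ be the space of classes with open stabiliser in $\Delta'$. For a one-variable function field $E/k$ inside $\tilde K$, let $U(E)\subset H(E)$ be the $H^1$ of its smooth projective model. The space $H'$ contains every $[x]$ and every $U(E)$, because compact subgroups of $\mathrm{GL}_n(\mathbb Q_\ell)$ of order prime to $\ell$ are finite.

By inflation–restriction, each class in $H'$ extends uniquely to a germ on $\Delta'$. Composing with $\sigma$ gives a linear map
$$\phi:H'\to H(\bar L),\qquad \phi(\sigma(g)\cdot\xi)=g\cdot\phi(\xi)\quad(g\in G_L).\tag{3}$$
It is injective by $(*)$.

### Uniqueness in Theorem 3

Suppose $\iota$ induces $\sigma$. Then $\iota(k)\subset m$. This is clear in case (II). In the other cases $\iota(k)$ lies in $(Lm)^i$, where only constants are infinitely $\ell$-divisible.

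Kummer theory now gives $\phi[x]=c[\iota x]$ for a fixed $c\in\mathbb Z_\ell^\times$. In particular $\iota x\notin m$ for $x\notin k$. By Lemma 1, two inducing embeddings differ by a fixed power of Frobenius on $\tilde K\smallsetminus k$, and hence everywhere.

## 4. Images of inertia groups

Put $b=b_L=k_0(t)$ in case (I). Otherwise put $b=k_0$ and $b_L=m_0$.

Call a valuation $w$ of $\bar L$ *horizontal* if it is trivial on $\bar b_L$ and its restriction to $Lm$ comes from a prime divisor of a normal model. Let $I_w\subset D_w\subset G_L$ be its inertia and decomposition groups. Choose a Sylow subgroup $T\cong\mathbb Z_\ell$ of $I_w$, and let $N$ be its normaliser in $D_w$.

If $P_w$ is the wild inertia group, then $P_wT$ is normal in $D_w$. The Frattini argument gives
$$D_w=P_wN.\tag{4}$$
The residue field of $w|_L$ is finitely generated over $b_L$. So $D_w$, and hence $N$, has open image in $G_{b_L}$.

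**Key Lemma 4.** *There is a valuation $v$ of $\tilde K$, trivial on $\bar b$, such that $\sigma(N)\subset D_v$ and $\sigma(T)\cap I_v$ is open in $\sigma(T)$.*

*Proof.* Put $\Theta=\sigma(T)$. If $\Theta=1$, take $v$ trivial. Assume $\Theta\ne1$.

The group $\Theta$ acts trivially on $\bar b$, by hypothesis in case (I) and by $(*)$ otherwise. Let $M=\tilde K^\Theta$. Then $\tilde K=M(\ell)$ and $k\subset M$, so $\Theta\cong\mathbb Z_\ell$ by Kummer theory. Let $v$ be the extension to $\tilde K$ of the canonical valuation of $M$. Since $\sigma(N)$ preserves $M$, it fixes $v$.

*The valuation $v$ is trivial on $\bar b$.* In case (II) every valuation is. In the other cases we use Topaz's argument. The image of $\sigma(N)$ in $G_b$ is an open subgroup $G_{b_1}$, and it fixes $v|_{\bar b}$. So $v|_{b_1}$ is Henselian. It is trivial by (V3) and admissibility.

If the residue field of $v|_M$ is $\ell$-closed, then $\Theta\subset I_v$ and we are done. So assume that $v|_M$ is the finest $\ell$-Henselian valuation of $M$.

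*An auxiliary valuation.* In all three cases the image of $\sigma(N)$ in $G_b$ has an infinite Sylow subgroup. Since $G_b$ has a torsion-free open subgroup, we can choose $\gamma$ in a Sylow subgroup of $\sigma(N)$ whose image in $G_b$ has infinite order. Replacing $\gamma$ by a power, we may assume it fixes $\mu_{2\ell}$. Put
$$\Lambda=\Theta\rtimes\overline{\langle\gamma\rangle}\cong\mathbb Z_\ell\rtimes\mathbb Z_\ell,\qquad M_0=\tilde K^\Lambda .$$
Then $\tilde K=M_0(\ell)$, and $\Theta$ is the kernel of $\Lambda\to G_b$.

The space $M_0^\times/\ell=H^1(\Lambda,\mathbb F_\ell)$ has dimension two. Its cup product is nonzero, by the Hochschild–Serre spectral sequence. Since $\tilde K$ is $\ell$-closed, $H^2(\Lambda,\mathbb F_\ell)$ injects into $H^2(G_{M_0},\mathbb F_\ell)$. The cup product is therefore alternating, because $\mu_{2\ell}\subset M_0$, and it satisfies the Steinberg relation. It follows that $x$ and $1-x$ are always linearly dependent in $M_0^\times/\ell$.

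Apply (V1) to a basis of the dual space. We obtain a valuation $v_0$ of $M_0$ whose principal units are $\ell$-th powers and whose value group is not $\ell$-divisible.

This valuation is $\ell$-Henselian. Otherwise it would split in a degree $\ell$ extension $M_0(\alpha)$ with $\alpha^\ell\in M_0$. Its extensions there would be immediate, so $\alpha=\beta u$ with $\beta\in M_0$ and $u$ a principal unit. Then $u^\ell$ would be a principal unit of $M_0$, making $\alpha^\ell$ an $\ell$-th power in $M_0$.

Extend $v_0$ to $\tilde K$. It is $\ell$-Henselian on $M$, hence coarser than $v$, hence trivial on $\bar b$. Its inertia group in $\Lambda$ is nontrivial and acts trivially on $\bar b$. That inertia group is therefore an open subgroup of $\Theta$. Finally $I_{v_0}\subset I_v$, since $v$ refines $v_0$. ∎

## 5. Curve fields go to curve fields

**Proposition 5.** *For each curve field $\mathcal E$ of $\tilde K/k$ there is a unique curve field $F=F(\mathcal E)$ of $\bar L/m$ such that $\phi[x]\in H(F)$ for all $x\in\mathcal E^\times$. The group $\sigma(G_{LF})$ acts trivially on $\mathcal E$, and $\phi[x]$ is ramified for some $x\in\mathcal E^\times$.*

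*Proof.* Uniqueness follows from (H1). In case (I) with $\mathcal E=\bar b$, take $F=\bar b$. We exclude this case from now on.

Fix $s\in\mathcal E\smallsetminus k$, and let $S$ be the span of the $\phi[x]$ with $x\in k_0(s)^\times$. It has infinite dimension. These classes $[x]$ are all fixed by one open subgroup of $\Delta'$. By (3) and (H2), $S\subset H(L')$ for some finite extension $L'/Lm$.

Since $\mathcal E$ is $\ell$-closed, it is a directed union of one-variable function fields $E\ni s$ of genus $\ge2$. Fix one of them and put $W=\phi(U(E))\neq0$. Enlarge $L'$ so that $W\subset H(L')$ and $L'$ has a smooth projective model $Y$.

Call a prime divisor of $Y$ *horizontal* if its valuation is trivial on $b_L$. Call it *special* if, in addition, some class in $S$ has nonzero residue along it.

**Step 1: there are infinitely many special divisors.** Suppose there are only finitely many. In cases (II) and (III) every divisor is horizontal. So $S$ lies in $H^1$ of an open subset of $Y$, which is impossible.

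In case (I), the element $s$ is transcendental over $\bar b$, and $\sigma(G_{L'\bar b})$ is open in $\operatorname{Aut}(\tilde K/K\bar b)$. So $S$ restricts injectively to $G_{L'\bar b}$. Its restriction lies in $H^1$ of a smooth model of $L'\bar b/\bar b$, which is again impossible.

**Step 2: $W$ has no residue along a horizontal divisor $Z$, and restricts to zero on $Z$ if $Z$ is special.** Extend $\operatorname{ord}_Z$ to a valuation $w$ of $\bar L$, and take $v$ from Key Lemma 4. Since $v$ is trivial on $k$, its restriction to $E$ is either trivial or a point of the projective model of $E$. So $U(E)$ vanishes on $I_v$. Hence $W$ vanishes on $T$, which is the first assertion.

Suppose $Z$ is special. Then some $[x]$ with $x\in E^\times$ does not vanish on $I_v$, so $v|_E$ is a point. The decomposition group of a point in $G_E$ equals its inertia group. Thus $U(E)$ vanishes on $D_v\cap\Delta$.

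It follows that $W$ vanishes on a Sylow subgroup of $N\cap\Delta_L$. By (4) this is a Sylow subgroup of $D_w\cap\Delta_L$. So $W$ vanishes on $D_w\cap G_{L'}$, which surjects onto $G_{m(Z)}$.

**Step 3: $W\subset H^1(V,\mathbb Q_\ell)$ for some dense open $V\subset Y$.** In cases (II) and (III), take $V=Y$.

In case (I), let $C$ be the smooth projective curve with function field $\bar b\cap L'$. Consider $Y\dashrightarrow C$ on its domain of definition. The non-horizontal divisors are the components of its fibres, and its generic fibre is geometrically irreducible.

Fix a special divisor $Z$. All but finitely many fibres are irreducible and meet the smooth locus of $Z$. Let $Y'$ be such a fibre, with its reduced structure. Let $z\in Y'$ be a smooth point of $Z$, and let $f$ be a local equation of $Y'$ at $z$.

For $\xi\in W$ put $e=\partial_{Y'}\xi$. By Step 2 and purity, $\xi-e[f]$ extends over $\operatorname{Spec}\mathcal O_{Y,z}$. Its restriction to $Z$ is $-e[f|_Z]$, which therefore extends over $\operatorname{Spec}\mathcal O_{Z,z}$. But $f|_Z$ is a nonzero non-unit of this regular local ring. Hence $e=0$. So $W$ has residues along only finitely many divisors.

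**Step 4: $W\subset H(F)$ for a curve field $F$.** Let $a:V\to A$ be the Albanese map, and view $W$ inside $H^1(A,\mathbb Q_\ell)$. For a special divisor $Z$ meeting $V$, let $Z^\circ$ be the smooth locus of $Z\cap V$. Let $A_Z$ be the semi-abelian subvariety generated by $a(Z^\circ)-a(Z^\circ)$.

For large $n$, the alternating sum map $(Z^\circ)^{2n}\to A_Z$ is dominant, hence injective on $H^1$. Classes in $H^1(A,\mathbb Q_\ell)$ are additive for the group law. So Step 2 shows that $W$ restricts to zero on $A_Z$.

Let $A'$ be the sum of all the $A_Z$. Then $W$ comes from $H^1(A/A',\mathbb Q_\ell)$. The map $V\to A/A'$ is nonconstant because $W\ne0$, and it contracts infinitely many prime divisors to points.

If its image had dimension $\ge2$, all these divisors would lie in a proper closed subset of $V$, by semicontinuity of fibre dimension. So the image is a curve. Take $F$ to be the algebraic closure of its function field.

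By (H1), $F$ does not change when $E$ is enlarged. Thus $\phi(U)\subset H(F)$, where $U=\bigcup_E U(E)$.

**Step 5: $\sigma(G_{LF})$ acts trivially on $\mathcal E$.** Let $\gamma\in\sigma(G_{LF})$. By (3) and the injectivity of $\phi$, it fixes $U$ pointwise. So $\gamma\mathcal E=\mathcal E$ by (H1).

Let $x\in\mathcal E\smallsetminus k$. Choose a finite extension $K'\subset\tilde K$ of $Kk$ that contains $x$ and is normal over $K$. Put $E_0=\mathcal E\cap K'$. Then $\mathcal E/E_0$ is normal, and $\gamma$ normalises $\Gamma=\operatorname{Aut}(\mathcal E/E_0)$.

The group $\Gamma$ acts faithfully on $U$, as one sees on finite normal subextensions of genus $\geq2$. Hence $\gamma$ centralises $\Gamma$. It therefore acts trivially on $H(E_0)=\operatorname{Hom}(\Gamma,\mathbb Q_\ell)$.

By (2) and Lemma 1, $\gamma x=x^q$ for some power $q$ of the characteristic exponent. The orbit of $x$ is finite, so $q=1$. Thus $\gamma$ fixes $\mathcal E\smallsetminus k$, and hence $\mathcal E$.

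**Conclusion.** Each $x\in\mathcal E^\times$ has all its $\ell$-power roots in $\mathcal E$. By Step 5, $\phi[x]$ vanishes on $G_{LF}$. Applying (H3) to a sufficiently large finite extension of $Lm$ gives $\phi[x]\in H(F)$. Some $\phi[x]$ is ramified, because special divisors exist. ∎

For $x\in\tilde K\smallsetminus k$, write $F(x)=F(\mathcal E)$, where $\mathcal E$ is the curve field containing $x$.

## 6. Three pencils

Let $M_1,M_2\subset\bar L$ be algebraically independent function fields of smooth projective curves $C_1,C_2$ over $m$. Put $M=M_1M_2$.

Call the fibres of the two projections of $C_1\times C_2$ *axes*. A function whose divisor is supported on axes lies in $M_1^\times M_2^\times$. If $f\in M_1$ and $h\in M_2$ are nonconstant and $\lambda\in m^\times$, then $f/h-\lambda$ vanishes on some curve that is not an axis.

**Lemma 6.** *Let $0\neq\xi_j\in H(M_j)$ for $j=1,2$, with $\xi_1$ ramified. Suppose $\xi_1-\xi_2\in H(F_3)$ for a curve field $F_3$. Then there are nonconstant $f\in M_1$ and $h\in M_2$, and $c\in\mathbb Q_\ell^\times$, such that*
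$$\xi_1=c[f],\qquad \xi_2=c[h],\qquad F_3\cap M=m(f/h).$$

*Proof.* Put $\xi_3=\xi_1-\xi_2$. By (H1) we have $\xi_3\ne0$, $F_3\ne\bar M_1,\bar M_2$, and $F_3\subset\bar M$. Since $G_M$ fixes $\xi_3$, it preserves $F_3$, again by (H1).

By (H3) and (H2), $M_3=F_3\cap M$ is the function field of a smooth projective curve $C_3$, and $\xi_3\in H(M_3)$. Let $\pi:C_1\times C_2\dashrightarrow C_3$ be the corresponding map.

If a prime divisor $Z$ dominates $C_3$, then $\partial_Z\xi_3=0$. Otherwise $\partial_Z\xi_3$ is a positive multiple of $\partial_{\pi(Z)}\xi_3$.

Since $\xi_1$ is ramified, $\pi$ contracts some axis $\{P\}\times C_2$. If $C_3$ had positive genus, $\pi$ would be a morphism, and it would factor through $C_1$ by the rigidity lemma. This would contradict $F_3\ne\bar M_1$. So $C_3=\mathbb P^1$.

As $H^1(\mathbb A^1,\mathbb Q_\ell)=0$, the class $\xi_3$ is ramified at two or more points. Choose a coordinate $z$ so that these include $0$ and $\infty$.

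On $C_1\times C_2$, the class $\xi_1-\xi_2$ has residues only along axes. So the fibres of $\pi$ over ramified points consist of axes. In particular $z=f/h$ with $f\in M_1$ and $h\in M_2$. Both are nonconstant, since $F_3\ne\bar M_1,\bar M_2$.

Every other fibre of $z$ contains a curve that is not an axis. Hence $\xi_3\in H^1(\mathbb G_m,\mathbb Q_\ell)=\mathbb Q_\ell[z]$. Now apply (H1). ∎

**Corollary 7.** *Suppose the fields $F(x)$ are not all equal. Then there are $c\in\mathbb Q_\ell^\times$ and an injective homomorphism $\psi:\tilde K^\times/k^\times\to\bar L^\times/m^\times$ with $\phi[x]=c\,\psi(x)$. Moreover $\psi(x)\in[F(x)^\times]$ for $x\notin k$.*

*Proof.* Choose $x_0$ with $\phi[x_0]$ ramified. If $F(y)\ne F(x_0)$, then $\phi[x_0]-\phi[y]\in H(F(x_0/y))$. Lemma 6 gives $\phi[x_0]=c[f]$ and $\phi[y]=c[h]$.

By (1), the class of $c$ modulo $\mathbb Q^\times$ is determined by $\phi[x_0]$. So one $c$ works for all such $y$.

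Each such $\phi[y]$ is ramified. Repeating the argument with $y$ in place of $x_0$ handles the elements $x$ with $F(x)=F(x_0)$. ∎

## 7. Recovering addition

**Proposition 8.** *In the situation of Corollary 7, there are $r\in\mathbb Q^\times$ and a field embedding $\iota:\tilde K\to\bar L$ such that $\psi(x)=r[\iota x]$ for all $x\in\tilde K^\times$.*

*Proof.* **Step 1: a coordinate for each pencil.** Fix $x,y$ with $F(x)\ne F(y)$. Fix a finite set $\Sigma\subset k$ containing $0$ and $1$, with $|\Sigma|\ge4$. Let $\mu$ range over the rational functions $X-a$ and $(X-a)/(X-a')$, for distinct $a,a'\in\Sigma$.

Choose function fields $M_1\subset F(x)$ and $M_2\subset F(y)$ such that $\psi(\mu(x))\in[M_1^\times]$ and $\psi(\mu(y))\in[M_2^\times]$ for all $\mu$. Put $M=M_1M_2$. Lemma 6 and (1) give
$$\psi(\mu(x))=c_\mu[f_\mu],\qquad\psi(\mu(y))=c_\mu[h_\mu],\qquad c_\mu\in\mathbb Q^\times.$$
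With $z_\mu=f_\mu/h_\mu$ and $F_\mu=F(\mu(x)/\mu(y))$, they also give $F_\mu\cap M=m(z_\mu)$.

Put $\eta_\mu=\psi(\mu(x)/\mu(y)-1)\in[F_\mu^\times]$. We have the identities
$$\frac{x-a}{y-a}-1=\frac{x-y}{y-a},\qquad \frac{(x-a)(y-a')}{(x-a')(y-a)}-1=\frac{(a-a')(x-y)}{(x-a')(y-a)}.$$
They show that
$$\eta_\mu-\psi(x-y)\in[M_1^\times M_2^\times].\tag{5}$$

The fields $F_X$ and $F_{X-1}$ are distinct. Otherwise $z_X$ and $z_{X-1}$ would generate the same field. Both have divisors supported on axes, so we would get $[z_{X-1}]=\pm[z_X]$. Then $\psi(x)$ and $\psi(x-1)$ would be proportional, contradicting injectivity.

For $\tau\in G_M$, (5) shows that $\tau\psi(x-y)-\psi(x-y)$ lies in $[F_X^\times]\cap[F_{X-1}^\times]=0$. So every $\eta_\mu$ is $G_M$-invariant. Using (H3) and taking a norm, we obtain a finite expansion
$$\eta_\mu=\sum_{\lambda\in m}e_{\mu,\lambda}[z_\mu-\lambda],\qquad e_{\mu,\lambda}\in\mathbb Q.$$
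By injectivity, $\eta_\mu$ is not proportional to $[z_\mu]$. So $e_{\mu,\lambda}\ne0$ for some $\lambda\neq0$.

Let $\nu>0$ be a common denominator of all the $e_{\mu,\lambda}$, and put
$$Q_\mu=\prod_{\lambda\ne0}(f_\mu-\lambda h_\mu)^{\nu|e_{\mu,\lambda}|}\in M_1\otimes_mM_2.$$
Along a prime divisor $Z$ that is not an axis, $f_\mu$ and $h_\mu$ are units, and at most one of the $f_\mu-\lambda h_\mu$ vanishes. So (5) gives $\operatorname{ord}_ZQ_\mu=\nu\,|\partial_Z\psi(x-y)|$. Hence all the $Q_\mu$ agree up to factors in $M_1^\times M_2^\times$.

For $0\ne Q\in M_1\otimes_m M_2$, take the smallest $m$-subspace $V_Q\subset M_1$ with $Q\in V_Q\otimes M_2$. Let $R(Q)$ be the field generated over $m$ by the ratios of its nonzero elements. This field is unchanged when $Q$ is multiplied by an element of $M_1^\times M_2^\times$. So $R=R(Q_\mu)$ is independent of $\mu$.

Expand $Q_\mu=\sum_{j\in J}\alpha_jf_\mu^jh_\mu^{d-j}$ with $\alpha_j\in m^\times$. Here $d>0$ and $0,d\in J$. The space $V_{Q_\mu}$ is spanned by the $f_\mu^j$ with $j\in J$. Therefore
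$$R=m(f_\mu^{n_\mu}),\qquad n_\mu=\gcd J.$$

So each $\psi(\mu(x))$ has a $\mathbb Q$-divisor supported at exactly two points of the projective line with function field $R$. Let $d_a$ be the divisor of $\psi(x-a)$. The $d_a$ are linearly independent of degree zero, and each difference $d_a-d_{a'}$ also has two-point support. Hence the supports of $d_a$ and $d_{a'}$ share exactly one point, and the coefficients there agree.

Four or more distinct two-element sets that meet pairwise have a common point. Choose a coordinate $u$ with its pole at that point. After an affine change of $u$, we get $r\in\mathbb Q^\times$ and $\beta:\Sigma\to m$ with
$$\psi(x-a)=r[u-\beta(a)]\quad(a\in\Sigma),\qquad\beta(0)=0,\quad\beta(1)=1.$$
Here $r=\pm c_X/n_X$. The same argument applies to $y$ with the same integers $n_\mu$, and its coefficient is again $\pm c_X/n_X$.

Let $p$ be the characteristic exponent of $m$. By Lemma 1, the cases $a=0,1$ already determine $(r,u)$ up to replacement by $(r/q,u^q)$ with $q\in p^{\mathbb Z}$. So we may let $\Sigma$ grow. For every $x\notin k$ we obtain
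$$\psi(x-a)=r_x[u_x-\beta_x(a)]\qquad(a\in k),$$
where $\beta_x:k\to m$ is injective and fixes $0$ and $1$.

We have $r_x/r_y\in\pm p^{\mathbb Z}$ whenever $F(x)\ne F(y)$, and hence for all $x,y\notin k$. After rescaling $\psi$ and twisting the $u_x$ by Frobenius, we may assume that every $r_x=\pm1$.

**Step 2: the signs agree.** Let $F(x)\ne F(y)$ and $a\in k$. Put
$$z=\frac{x-a}{y-a},\qquad \epsilon=r_z,\qquad P=(u_x-\beta_x(a))^{r_x},\qquad P'=(u_y-\beta_y(a))^{r_y}.$$
Then $[u_z]=\epsilon[P/P']$ and $\psi(x-y)=[P']+\epsilon[u_z-1]$. So for some $\lambda_a\in m^\times$,
$$\psi(x-y)=\epsilon\,[P^\epsilon-\lambda_aP'^{\,\epsilon}].\tag{6}$$

Suppose $r_x\ne r_y$. Then the divisor of $\psi(x-y)$ in the $(u_x,u_y)$-plane contains one of the lines $u_x=\beta_x(a)$ and $u_y=\beta_y(a)$. This cannot hold for infinitely many $a$. So all the $r_x$ agree, and we may assume they equal $1$.

**Step 3: the embedding.** Now $u_x$ is the unique element with $\psi(x)=[u_x]$ and $\psi(x-1)=[u_x-1]$. This uniqueness gives
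$$u_{1-x}=1-u_x,\qquad u_{x/a}=u_x/\beta_x(a)\quad(a\in k^\times).$$

If $F(x)\ne F(y)$, then $1,u_x,u_y$ are linearly independent over $m$. By (6), both $\lambda_a$ and $\beta_x(a)-\lambda_a\beta_y(a)$ are independent of $a$. Taking $a=0,1$ gives $\lambda_a=1$ and $\beta_x=\beta_y$. So $\psi(x-y)=[u_x-u_y]$, and therefore $u_{x/y}=u_x/u_y$.

It follows that all the $\beta_x$ coincide. Define $\iota$ to be this common map on $k$, and put $\iota(x)=u_x$ for $x\notin k$. We have shown that
$$\iota(x/y)=\iota(x)/\iota(y)\quad\text{if }x\notin k,\text{ and either }y\in k^\times\text{ or }F(y)\ne F(x).\tag{7}$$

Let $y,y'\in\tilde K^\times$. Choose $x_1,x_2$ with $F(x_1)\ne F(x_2)$, and put $x=x_1^{n_1}x_2^{n_2}$. For a fixed curve field $F$, the pairs $(n_1,n_2)$ for which $\psi(x)$ lies in a given coset of $[F^\times]$ are contained in a line.

Avoiding finitely many lines, we can arrange that (7) applies to $(x,y)$, to $(x/y,y')$ and to $(x,yy')$. Computing $\iota(x/yy')$ in two ways gives $\iota(yy')=\iota(y)\iota(y')$.

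The identity $\iota(1-x)=1-\iota(x)$ holds for $x\notin k$. So $\iota(y-y')=\iota(y)-\iota(y')$ whenever $y'/y\notin k$. Writing $1-a=(x-a)-(x-1)$ extends the first identity to $a\in k$. A multiplicative map satisfying that identity everywhere is additive. So $\iota$ is a field embedding. ∎

## 8. Proofs of the theorems

### Theorem 3

Uniqueness was proved in §3.

Suppose first that all the $F(x)$ equal one field $F$. By (3), $gF(x)=F(\sigma(g)x)$, so $F$ is $G_L$-stable. By Proposition 5, $\sigma(G_{LF})$ acts trivially on every curve field of $\tilde K$. Hence $\sigma(G_{LF})=1$.

Otherwise, Corollary 7 and Proposition 8 give an embedding $\iota$ with $\phi[x]=c[\iota x]$ for a fixed $c\ne0$. By (2) and (3),
$$[\iota\sigma(g)x]=\varepsilon(g)\,[g\iota x],\qquad\varepsilon(g)=\chi(\sigma g)/\chi(g).$$
Lemma 1 gives $\varepsilon(g)\in p^{\mathbb Z}$ and $\iota\sigma(g)x=(g\iota x)^{\varepsilon(g)}$ for $x\notin k$. The group $\varepsilon(G_L)$ is compact and countable, hence finite. It lies in the torsion-free group $p^{\mathbb Z}$, so it is trivial. Thus $\iota$ induces $\sigma$.

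Finally, suppose we are in case (I) and $\sigma(G_{LF})=1$. Then $G_{LF}$ fixes $\bar b$, so $t$ is infinitely $\ell$-divisible in $(LF)^i$. Hence $t\in F$, and $F=\bar b$.

But $\sigma(G_{L\bar b})$ is open in $\operatorname{Aut}(\tilde K/K\bar b)$, so the latter group is finite. This forces $K$ to be algebraic over $b$. Then $\tilde K=\bar b$, and the inclusion induces $\sigma$. ∎

### Theorem A

Choose $k_0\subset B$ with $B/k_0$ finitely generated, and $t\in B$ transcendental over $k_0$. Take $\tilde K=\bar K$. For the pro-$\ell$ version, take instead the perfect closure of the maximal pro-$\ell$ extension of $K\bar B$.

An open homomorphism $\sigma$ over $G_B$ falls under case (I), so it is induced by some $\iota$. Both $\iota|_{\bar B}$ and the inclusion induce $G_L\to G_B$. By the uniqueness in Theorem 3, applied to that map, they differ by a power of Frobenius. So exactly one embedding inducing $\sigma$ is the identity on $\bar B$. It maps $K$ into $L^i$.

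Conversely, since $K/B$ is regular, every $B$-embedding $K\to L^i$ extends to a $\bar B$-embedding $\tilde K\to\bar L$. The extension induces an open homomorphism over $G_B$. It is unique up to $\operatorname{Aut}(\tilde K/K\bar B)$, and changing it conjugates the homomorphism. This gives the bijection. ∎

### Theorem C

Apply case (III) of Theorem 3 with $\tilde K=\bar K$. In the second alternative, take $F_0=F\cap L$ and use (H3). ∎

### Theorem B

For a number field $M$ with $r_2$ complex places, class field theory gives
$$r_2+1\le\dim\operatorname{Hom}(G_M,\mathbb Q_\ell)\le[M:\mathbb Q].\tag{8}$$

*The characteristics agree.* If $\operatorname{char}K=p>0$, then $\operatorname{Hom}(\sigma(G_L),\mathbb Q_p)$ is infinite-dimensional by Artin–Schreier–Witt theory. Lemma 2 and (8) force $\operatorname{char}L=p$.

If $\operatorname{char}K=0$, then by (8) some open subgroup of $\sigma(G_L)$ has two independent homomorphisms to $\mathbb Q_\ell$, for every $\ell$. Lemma 2 forces $\operatorname{char}L=0$.

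*Characteristic $p$.* Apply case (II) of Theorem 3 with $k_0=m_0=\mathbb F_p$. In the second alternative, take $F_0=F\cap L$ and use (H3).

*Characteristic zero.* Let $\mathcal V=\varinjlim\operatorname{Hom}(G_M,\mathbb Q_\ell)$, where $M$ runs over number fields. The group $G_{\mathbb Q}$ acts faithfully on $\mathcal V$, a fact also used in [OA2]. Indeed, if $M/\mathbb Q$ is Galois and totally imaginary, (8) shows that $\operatorname{Hom}(G_M,\mathbb Q_\ell)$ is strictly larger than the corresponding space for any proper subfield.

The composite $G_L\to G_K\to G_{\mathbb Q}$ embeds $\mathcal V$ equivariantly into the space of germs of homomorphisms on $G_L$. By Lemma 2, $G_{L\bar{\mathbb Q}}$ acts trivially on that space. So its image in $G_{\mathbb Q}$ is trivial.

Thus $\sigma$ induces an open homomorphism $G_{m_0}\to G_{k_0}$, where $k_0$ and $m_0$ are the number fields of constants of $K$ and $L$. By [OA2, Theorem 1.1], every open homomorphism between absolute Galois groups of number fields is geometric. Use the resulting embedding to identify $\bar k_0$ with $\bar m_0$. Then $\sigma:G_L\to G_{Km_0}$ is an open homomorphism over $G_{m_0}$. It is geometric by [Mo, Theorem B].

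*Reduction to global function fields.* Assume the conjecture for pairs of global function fields, and suppose $\sigma$ factors through $G_{F_0}$. Choose a transcendental $t\in K$.

The composite $G_{F_0}\to G_K\to G_{\mathbb F_p(t)}$ is open, so it is induced by an embedding. After a Frobenius twist, this embedding sends $t$ into $F_0\subset L$. We are now in case (I), so $\sigma$ is geometric by Theorem 3. ∎
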